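\documentclass[12pt,a4paper]{article}
\usepackage[margin=1in,nohead]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\LOCAL}{\mathrm{LOCAL}}
\DeclareMathOperator{\lo}{lo}
\DeclareMathOperator{\hi}{hi}

\title{Nearly tight bounds on the locality of stable orientations and stable assignments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine the distributed complexity of finding a stable orientation, up to a factor polylogarithmic in the number $n$ of vertices.
Stability means that the indegree of the head of each edge exceeds the indegree of its tail by at most one.
In graphs of maximum degree $\Delta$, the answer is $\min(\sqrt{\Delta}, n^{1/3})$ rounds of the $\LOCAL$ model.
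The previous algorithms use $O(\Delta^5)$ and $O(\Delta^4)$ rounds.
Our algorithm is deterministic, while the lower bound holds even for randomized and quantum algorithms.
Both bounds extend to stable assignments, also known as locally optimal semi-matchings, with no dependence on the degrees of the customers.
\end{abstract}

\section{Introduction}

An algorithm in the $\LOCAL$ model of Linial \cite{Linial} is run by the vertices of a graph, which exchange messages with their neighbors in synchronous rounds.
After $T$ rounds, the output of a vertex is a function of its neighborhood of radius $T$.
Hence, the round complexity of a problem tells us how far the vertices have to see in order to solve it.

One of the simplest load balancing problems in this model is the following.
Each vertex is a server, and each edge is a customer that has to use one of its two endpoints.
We orient the edge towards the chosen endpoint, so the load of a server is its indegree.
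The orientation is \emph{stable} if no customer could lower the load it experiences by switching to its other endpoint.
For example, an orientation of a cycle is stable if and only if no source is adjacent to a sink.
Stable orientations always exist, because every profitable switch decreases the sum of the squares of the loads.
If the customers may choose from more than two servers, then the same definition gives \emph{stable assignments}.
These are the pure Nash equilibria of the corresponding congestion game, and they are the locally optimal solutions of the semi-matching problem of Harvey, Ladner, Lov\'asz and Tamir \cite{HLLT}.

The distributed problem was studied by Czygrinow, Han\'ckowiak, Szyma\'nska and Wawrzyniak \cite{CHSW}.
They found a stable solution in $O(\Delta^5)$ rounds, where $\Delta$ is the maximum degree, and they showed that it is a 2-approximation of the optimal semi-matching.
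Brandt, Keller, Rybicki, Suomela and Uitto \cite{BKRSU} improved the running time to $O(\Delta^4)$ for orientations, and to $O(\Gamma\Delta^4)$ for assignments with customer degrees at most $\Gamma$ and server degrees at most $\Delta$.
They also proved a lower bound of $\Omega(\Delta)$, leaving the true complexity open.
Their hard instances are exponentially large in $\Delta$, so in terms of the number $n$ of vertices, this lower bound is at most logarithmic.

Several related problems have been considered.
Feuilloley, Hirvonen and Suomela \cite{FHS} studied locally optimal load balancing when the load can be moved along the edges without restriction.
Ghaffari and Su \cite{GhSu} computed orientations with nearly minimum maximum load, and Christiansen, van der Hoog and Rotenberg \cite{CHR} approximated the load of every vertex in the optimal fractional orientation.
These last two results allow a multiplicative error, whereas stability is an additive condition.
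Balliu et al.\ \cite{Potential} showed that a wide class of local optimality problems can be solved in polylogarithmic time if the degrees are bounded by a constant.

In the present paper, we show that the complexity of both problems is $\min(\sqrt{\Delta}, n^{1/3})$, up to a factor polylogarithmic in $n$.
In particular, the linear lower bound in $\Delta$ is specific to very large graphs: once a factor of $\log^{O(1)} n$ is allowed, the correct exponent of $\Delta$ is $1/2$.
On the other hand, no algorithm solves the problem in polylogarithmic time on all graphs.
Our algorithm is faster than the one in \cite{BKRSU} as soon as $\Delta \ge \log n$.
It gives no improvement for constant $\Delta$, and we do not determine the best running time that is independent of $n$.

The algorithm first finds a nearly stable fractional solution, then it rounds this solution, and finally it corrects the result along a single matching.
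The fractional solution is the optimum of a regularized convex problem.
For graphs, it is the $\varepsilon$-balanced allocation used by Anantharam and Salez \cite{AnSa} in their work on the balanced loads of Hajek \cite{Hajek}.
They showed that it can be approximated from neighborhoods whose radius is roughly linear in $\Delta$.
We obtain the smaller radius from a weighted $\ell_2$ estimate, in the style of Combes and Thomas \cite{CoTh}.
The rounding uses short augmenting paths, which are found by a ball growing argument as in \cite{GhSu}.
Since we only have an additive slack, we first make the support of the fractional solution sparse by cancelling its short cycles.

In the final section, we extend the lower bound to non-signaling algorithms, which include quantum algorithms.

\section{Model and results}

An instance consists of a set $S$ of servers, a set $C$ of customers, and a nonempty set $N(c) \subseteq S$ for each $c \in C$.
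Its \emph{incidence graph} is the bipartite graph that joins each customer $c$ to the elements of $N(c)$.
The degree of every server is at most $\Delta$, and the degrees of the customers are arbitrary.

An \emph{assignment} is a function $a \colon C \to S$ with $a(c) \in N(c)$ for all $c$.
The \emph{load} of a server is $d(s) = |a^{-1}(s)|$.
The assignment is \emph{stable} if
\begin{equation} \label{stable}
\forall c \in C,\ \forall t \in N(c) \colon \quad d\big(a(c)\big) \le d(t) + 1.
\end{equation}

In the \emph{stable assignment problem}, the communication network is the incidence graph, and each customer has to output its server.
In the \emph{stable orientation problem}, the network is a simple graph $G$, the servers are its vertices, and the customers are its edges.
Here each vertex has to output the orientations of its edges.
In both problems, $n \ge 2$ denotes the number of nodes of the network.
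Thus there are at most $n$ servers and at most $n^2$ customers, and we may assume that $1 \le \Delta \le n$.

The nodes know $n$ and $\Delta$, and they have distinct identifiers of $O(\log n)$ bits.
There is no limit on the size of the messages or on the local computation.
An edge of $G$ can be simulated by one of its endpoints, so we describe all algorithms on the incidence graph.

\subsection{Upper and lower bounds}

\begin{Theorem} \label{upper}
The stable orientation problem and the stable assignment problem can be solved deterministically in
\begin{equation*}
O\Big( \min\big( \sqrt{\Delta}\, \log n,\ n^{1/3} \log^{2/3} n \big) \Big) + (\log n)^{3 + o(1)}
\end{equation*}
rounds.
\end{Theorem}

\begin{Theorem} \label{lower}
Let $L = \big\lfloor \min\big( (\Delta/2)^{1/2}, (n/3)^{1/3} \big) \big\rfloor$.
Assume that a randomized algorithm solves one of the two problems with probability greater than $1/2$ on every instance with parameters $n$ and $\Delta$.
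Then it uses at least $\lfloor L/15 \rfloor - 1$ rounds, even if the nodes share their random bits.
\end{Theorem}

\begin{Corollary} \label{tight}
For all $\Delta \le n$, the deterministic and the randomized complexities of both problems are equal to $\min(\sqrt{\Delta}, n^{1/3})$, up to a factor polylogarithmic in $n$.
Without a bound on the degrees, they are $\Omega(n^{1/3})$ and $O(n^{1/3} \log^{2/3} n)$.
\end{Corollary}

\subsection{Fractional assignments and their rounding}

A \emph{fractional assignment} $x$ consists of a probability vector $x_c = (x_{cs})_{s \in N(c)}$ for each customer $c$, which is stored at $c$.
We put $x_{cs} = 0$ if $s \notin N(c)$.
The load of a server is $y(s) = \sum_c x_{cs}$.
We call $x$ \emph{nearly stable} if
\begin{equation} \label{nearly}
\forall c \in C,\ \forall s, t \in N(c) \colon \quad x_{cs} > 0 \ \Rightarrow\ y(s) \le y(t) + \tfrac14.
\end{equation}

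Theorem~\ref{upper} is based on the following two statements.

\begin{Proposition} \label{fractional}
A nearly stable fractional assignment can be computed deterministically in $O\big( \min( \sqrt{\Delta}\, \log n,\ n^{1/3} \log^{2/3} n ) \big)$ rounds.
\end{Proposition}

\begin{Proposition} \label{rounding}
Given any fractional assignment $x$ with loads $y$, we can compute deterministically in $(\log n)^{3+o(1)}$ rounds an assignment $a$ with loads $d$ such that
\begin{equation} \label{roundeq}
\forall c \in C \colon\ x_{c, a(c)} > 0, \qquad \text{and} \qquad \forall s \in S \colon\ \big| d(s) - y(s) \big| < \tfrac54.
\end{equation}
\end{Proposition}

Note that the running time of the rounding does not depend on $\Delta$.
Hence, the polynomial part of the complexity comes entirely from the fractional problem.

\section{Proofs}

\subsection{Proof of Proposition~\ref{fractional}}

We may ignore the servers of degree 0.
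Let $\eta = 1/8$, and let $\|\cdot\|$ denote the Euclidean norm.
For a vector of prices $p \in \R^S$ and a customer $c$, let $x_c(p)$ be the probability vector $u$ on $N(c)$ that minimizes $\langle p, u \rangle + \frac{\eta}{2} \|u\|^2$.
It is characterized by the condition
\begin{equation} \label{optimality}
\big\langle p + \eta x_c(p),\ u - x_c(p) \big\rangle \ge 0 \quad \text{for every probability vector $u$ on $N(c)$.}
\end{equation}

\begin{Lemma} \label{response}
For all $p, q \in \R^S$, $c \in C$ and $s, t \in N(c)$, we have
\begin{gather}
x_{cs}(p) > 0 \ \Rightarrow\ p_s \le p_t + \eta, \label{support} \\
\big\langle p - q,\ x_c(p) - x_c(q) \big\rangle \le -\eta \big\| x_c(p) - x_c(q) \big\|^2. \label{monotone}
\end{gather}
\end{Lemma}

\begin{proof}
If $x_{cs}(p) > 0$, then we can obtain $u$ from $x_c(p)$ by moving some mass from $s$ to $t$.
With this $u$, condition \eqref{optimality} gives $p_s + \eta x_{cs}(p) \le p_t + \eta x_{ct}(p)$, which implies \eqref{support}.
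To get \eqref{monotone}, write \eqref{optimality} for $p$ with $u = x_c(q)$, and for $q$ with $u = x_c(p)$, and add the two inequalities.
\end{proof}

Let $x^*$ be the unique fractional assignment that minimizes the strictly convex function
\begin{equation*}
\frac12 \sum_{s \in S} y(s)^2 + \frac{\eta}{2} \sum_{c \in C} \|x_c\|^2.
\end{equation*}
We call the load vector $p$ of $x^*$ the \textbf{equilibrium} of the instance.
The optimality condition in the variable $x_c$ is exactly \eqref{optimality}, so $x^*_c = x_c(p)$.
Therefore,
\begin{equation} \label{equilibrium}
\forall s \in S \colon \quad p_s = \sum_{c \in C} x_{cs}(p) \in [0, \Delta].
\end{equation}

We say that two servers are adjacent if they have a common customer.
Let us fix a server $o$, and let the \textbf{layer} $S_i$ be the set of servers at distance $i$ from $o$ in this sense.
Each set $N(c)$ meets at most two layers, and these are consecutive.
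For a nonempty layer $S_i$, let $\Delta_i \ge 1$ denote the largest degree of a server in it.
Then
\begin{equation} \label{degsum}
\sum_i \Delta_i \le 3n.
\end{equation}
Indeed, in the orientation problem we have $\Delta_i \le |S_{i-1}| + |S_i| + |S_{i+1}|$.
In the assignment problem, each of the at most $n$ customers contributes to at most two terms.

The next lemma says that distant customers have little effect on the equilibrium at $o$.

\begin{Lemma} \label{decay}
Assume that $R \ge 1$ and $S_R \ne \emptyset$.
Let $C'$ be the set of customers with a neighbor in $S_0 \cup \ldots \cup S_R$.
Let $p$ be the equilibrium of the instance, and let $q$ be the equilibrium after deleting the customers outside $C'$.
Then
\begin{equation*}
(p_o - q_o)^2 \le 4 n^4 \exp\Big( -\frac14 \sum_{i=1}^R \Delta_i^{-1/2} \Big).
\end{equation*}
\end{Lemma}

\begin{proof}
Let $z = p - q$, and let $w_c = x_c(p) - x_c(q)$ for $c \in C'$.
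All customers of the servers in $S_0 \cup \ldots \cup S_R$ belong to $C'$, so \eqref{equilibrium} gives
\begin{equation} \label{zsum}
\forall s \in S_0 \cup \ldots \cup S_R \colon \quad z_s = \sum_{c \in C'} w_{cs}.
\end{equation}

Put $\alpha_i = 1 / (2\sqrt{\Delta_i})$, and define weights by
\begin{equation*}
\rho_R = 1, \qquad \rho_{i-1} = (1 + \alpha_i) \rho_i \quad (1 \le i \le R).
\end{equation*}
Let $\rho(s) = \rho_i$ if $s \in S_i$ with $i \le R$, and let $\rho(s) = 0$ for all other servers.
For $c \in C'$, let $\rho(c) = \max_{s \in N(c)} \rho(s)$, which is at least 1.
Then
\begin{align*}
\sum_{s \in S} \rho(s) z_s^2
&\mathop{=}^{\eqref{zsum}} \sum_{c \in C'} \Big( \rho(c) \langle z, w_c \rangle + \sum_{s \in N(c)} \big( \rho(s) - \rho(c) \big) z_s w_{cs} \Big) \\
&\mathop{\le}^{\eqref{monotone}} \sum_{c \in C'} \sum_{s \in N(c)} \Big( -\eta \rho(c) w_{cs}^2 + \big( \rho(s) - \rho(c) \big) z_s w_{cs} \Big).
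\end{align*}
We apply the inequality $-A w^2 + B w \le B^2 / (4A)$ to each term.
As $1/(4\eta) = 2$, we obtain
\begin{equation} \label{energy}
\sum_{s \in S} \rho(s) z_s^2 \le \sum_{c \in C'} \sum_{s \in N(c)} \frac{2 \big( \rho(c) - \rho(s) \big)^2}{\rho(c)}\, z_s^2.
\end{equation}

Consider the contribution of a server $s \in S_i$ to the right-hand side.
If $i = 0$, then it is zero.
If $1 \le i \le R$, then $\rho(c) \in \{\rho_{i-1}, \rho_i\}$ for each of the at most $\Delta_i$ customers of $s$, so the contribution is at most
\begin{equation*}
\Delta_i \cdot \frac{2 \alpha_i^2 \rho_i^2}{\rho_{i-1}}\, z_s^2 \le \frac12 \rho(s) z_s^2.
\end{equation*}
If $i = R + 1$, then $\rho(s) = 0$, and $\rho(c) = 1$ for the customers of $s$ in $C'$.
Since $|z_s| \le \Delta$, the contribution is at most $2 \Delta^3 \le 2n^3$.
No other server occurs in the sum.

Thus \eqref{energy} yields $\frac12 \sum_s \rho(s) z_s^2 \le 2 n^4$, and in particular, $\rho_0 z_o^2 \le 4 n^4$.
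Finally,
\begin{equation*}
\ln \rho_0 = \sum_{i=1}^R \ln(1 + \alpha_i) \ge \sum_{i=1}^R \frac{\alpha_i}{2} = \frac14 \sum_{i=1}^R \Delta_i^{-1/2}. \qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Proposition~\ref{fractional}]
Let us set
\begin{equation*}
\xi = \frac{1}{144 n^2}, \qquad \Lambda = \ln \frac{4n^4}{\xi^2} = O(\log n), \qquad R = \Big\lceil \min\big( 4 \Lambda \sqrt{\Delta},\ (48 n \Lambda^2)^{1/3} \big) \Big\rceil.
\end{equation*}
In $O(R)$ rounds, each server $o$ learns its set $C'$ from Lemma~\ref{decay}, together with the sets $N(c)$ for $c \in C'$.
It computes the equilibrium $q$ of this smaller instance, and it announces the price $\hat{p}_o = q_o$.
Each customer $c$ then outputs $x_c = x_c(\hat{p})$.

We claim that $|\hat{p}_o - p_o| \le \xi$, where $p$ is the equilibrium of the whole instance.
If $S_R = \emptyset$, then $o$ has seen its whole component, so $\hat{p}_o = p_o$.
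Otherwise, the bound $\Delta_i \le \Delta$, and \eqref{degsum} with the convexity of $t \mapsto t^{-1/2}$, show that
\begin{equation*}
\frac14 \sum_{i=1}^R \Delta_i^{-1/2} \ge \frac14 \max\Big( \frac{R}{\sqrt{\Delta}},\ \frac{R^{3/2}}{\sqrt{3n}} \Big) \ge \Lambda.
\end{equation*}
Hence, the claim follows from Lemma~\ref{decay}.

By \eqref{monotone} and the Cauchy--Schwarz inequality, $\|x_c(\hat{p}) - x_c(p)\| \le \|\hat{p} - p\| / \eta \le 8 \sqrt{n}\, \xi$.
Using \eqref{equilibrium}, we see that the loads $y$ of the output satisfy
\begin{equation*}
\big| y(s) - \hat{p}_s \big| \le \big| y(s) - p_s \big| + \xi \le 8 \Delta \sqrt{n}\, \xi + \xi \le 9 n^2 \xi = \tfrac{1}{16}.
\end{equation*}
If $x_{cs} > 0$ and $t \in N(c)$, then $\hat{p}_s \le \hat{p}_t + \frac18$ by \eqref{support}.
Consequently, $y(s) \le y(t) + \frac14$.
\end{proof}

\subsection{Proof of Proposition~\ref{rounding} and Theorem~\ref{upper}}

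A \textbf{sweep} of radius $r$ is a sequential procedure that visits each node of the incidence graph once.
During a visit, it may read and rewrite the data stored within distance $r$ of the visited node.
All of our sweeps will be correct for every order of the visits.

The next lemma is the standard simulation of Ghaffari, Kuhn and Maus \cite{GKM}.
It relies on the following theorem of Ghaffari and Grunau \cite{GhGr}, which improves on the first polylogarithmic bound of Rozho\v{n} and Ghaffari \cite{RoGh}.
In a graph with $M$ nodes and identifiers of $O(\log M)$ bits, we can compute deterministically in $(\log M)^{2 + o(1)}$ rounds a partition of the nodes into clusters of diameter $O(\log M)$, and a coloring of the clusters with $O(\log M)$ colors in which adjacent clusters have different colors.

\begin{Lemma} \label{sweep}
A sweep of radius $r \ge 1$ can be executed deterministically, for some order of the visits, in $r (\log n)^{2 + o(1)}$ rounds.
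\end{Lemma}

\begin{proof}
Apply the above theorem to the graph that joins two nodes if their distance in the incidence graph is at most $2r$.
One round in this graph takes $2r$ rounds to simulate.
Different clusters of the same color have disjoint $r$-neighborhoods, so they can be processed at the same time.
We take the colors one by one.
In each cluster of the current color, a leader collects the $r$-neighborhood of the cluster, performs the visits, and sends back the result.
This takes $O(r \log n)$ rounds per color.
\end{proof}

For a fractional assignment $x$, let $F$ be the subgraph of the incidence graph formed by the edges $cs$ with $0 < x_{cs} < 1$.
We call a customer \textbf{split} if it has an edge in $F$.
A split customer $c$ has at least two neighbors in $F$, and these are exactly the servers $s$ with $x_{cs} > 0$.
Let $k = \lceil \log_2 n \rceil$.
We say that $x$ is \textbf{sparse} if $F$ has no cycle of length at most $4k$.

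\begin{Lemma} \label{cancel}
A sweep of radius $O(\log n)$ can transform any fractional assignment into a sparse one, without changing the loads and without making any zero entry positive.
\end{Lemma}

\begin{proof}
Assume that $F$ has a cycle of length at most $4k$ through the visited node.
As $F$ is bipartite, we can alternately increase and decrease $x$ by the same amount along the cycle, until an entry reaches 0 or 1.
This preserves the sum of the entries at every customer and at every server.
It removes at least one edge from $F$, and it adds none.
We repeat this step until no such cycle goes through the visited node.
Since $F$ only loses edges, no such cycle appears later.
\end{proof}

\begin{Lemma} \label{few}
If $x$ is sparse and $U \subseteq S$, then at most $2|U|$ customers have two or more $F$-neighbors in $U$.
\end{Lemma}

\begin{proof}
Represent each such customer by an edge between two of its $F$-neighbors in $U$.
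We get a graph on $U$ with no parallel edges and no cycles of length at most $2k$.
If it had more than $2|U|$ edges, then by repeatedly deleting vertices of degree at most 2, we would find a subgraph of minimum degree at least 3.
A ball of radius $k$ in this subgraph would have at least $1 + 3(2^k - 1) > n$ vertices, which is impossible.
\end{proof}

Now let $x$ be sparse with loads $y$, and let $a$ be an assignment with loads $d$ such that $x_{c, a(c)} > 0$ for all $c$.
We define a directed graph on the servers.
There is an \textbf{arc} from $s$ to $t \ne s$ if some customer $c$ satisfies $a(c) = s$ and $x_{ct} > 0$.
\textbf{Augmenting} along a directed path means that for each of its arcs, we move one such customer from $s$ to $t$.
These customers are distinct, as they are assigned to distinct servers.
The load of the first server decreases by one, the load of the last server increases by one, and all other loads remain the same.
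Let
\begin{equation*}
\lo(s) = \big\lfloor y(s) - \tfrac14 \big\rfloor \qquad \text{and} \qquad \hi(s) = \big\lceil y(s) + \tfrac14 \big\rceil.
\end{equation*}

\begin{Lemma} \label{paths}
For every server $o$, there is a directed path of length $O(\log n)$ from $o$ to a server $t$ with $d(t) < \hi(t)$.
There is also a directed path of length $O(\log n)$ to $o$ from a server $t'$ with $d(t') > \lo(t')$.
\end{Lemma}

\begin{proof}
For $U \subseteq S$, write $x_c(U) = \sum_{s \in U} x_{cs}$, and let $I(\cdot)$ denote the indicator function.

Let $U_i$ be the set of servers that can be reached from $o$ in at most $i$ steps.
Let $m_i$ be the number of split customers all of whose $F$-neighbors are in $U_i$.
By Lemma~\ref{few}, we have $m_i \le 2|U_i| \le 2n$.
Assume that $d(s) \ge \hi(s)$ for all $s \in U_i$.
Then
\begin{equation*}
\frac{|U_i|}{4} \le \sum_{s \in U_i} \big( d(s) - y(s) \big) = \sum_{c \in C} \Big( I\big(a(c) \in U_i\big) - x_c(U_i) \Big).
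\end{equation*}
Each term on the right is at most 1.
It is positive only if $a(c) \in U_i$ and $c$ has an $F$-neighbor outside $U_i$.
Such a customer is counted in $m_{i+1}$, but not in $m_i$.
Therefore,
\begin{equation} \label{growth}
m_{i+1} \ge m_i + \frac{|U_i|}{4} \ge \max\Big( \frac14,\ \frac98 m_i \Big).
\end{equation}
As $m_i \le 2n$ for every $i$, our assumption must fail for some $i = O(\log n)$.
This proves the first statement.

For the second statement, let $U_i$ be the set of servers from which $o$ can be reached in at most $i$ steps.
This time, let $m_i$ be the number of split customers $c$ such that $U_i$ contains $a(c)$ and at least one more $F$-neighbor of $c$.
Again, $m_i \le 2|U_i|$ by Lemma~\ref{few}.
If $d(s) \le \lo(s)$ for all $s \in U_i$, then
\begin{equation*}
\frac{|U_i|}{4} \le \sum_{s \in U_i} \big( y(s) - d(s) \big) = \sum_{c \in C} \Big( x_c(U_i) - I\big(a(c) \in U_i\big) \Big).
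\end{equation*}
Each term on the right is at most 1, and it is positive only if $a(c) \notin U_i$ and $c$ has an $F$-neighbor in $U_i$.
In this case $a(c) \in U_{i+1}$, so $c$ is counted in $m_{i+1}$, but not in $m_i$.
Thus \eqref{growth} holds, and we conclude as before.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{rounding}]
First we make $x$ sparse by Lemma~\ref{cancel}, and each customer $c$ chooses a server $a(c)$ with $x_{c, a(c)} > 0$.
Augmentations preserve this property.

Then we perform a second sweep, in which the visit of a server $o$ goes as follows.
As long as $d(o) > \hi(o)$, we augment along a path of the first kind in Lemma~\ref{paths}.
As long as $d(o) < \lo(o)$, we augment along a path of the second kind.
Each augmentation brings $d(o)$ closer to the interval $[\lo(o), \hi(o)]$, and it does not increase the distance of any other load from its own interval.
Hence, at the end of the sweep we have $\lo(s) \le d(s) \le \hi(s)$ for all $s$, which implies $|d(s) - y(s)| < \frac54$.

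Both sweeps have radius $O(\log n)$, so Lemma~\ref{sweep} gives the running time.
\end{proof}

The rounded assignment need not be stable.
However, we show that it can be corrected by changing each load at most once.

\begin{proof}[Proof of Theorem~\ref{upper}]
We apply Proposition~\ref{fractional} and then Proposition~\ref{rounding}.
By \eqref{nearly} and \eqref{roundeq}, the resulting assignment $a$ satisfies
\begin{equation} \label{cheap}
\forall c \in C,\ \forall t \in N(c) \colon \quad y\big(a(c)\big) \le y(t) + \tfrac14,
\end{equation}
and its errors $e(s) = d(s) - y(s)$ satisfy $|e(s)| < \frac54$.

We call a pair $(s, t)$ of servers \textbf{bad} if $d(s) \ge d(t) + 2$, and there is a customer $c$ with $a(c) = s$ and $t \in N(c)$.
For a bad pair, \eqref{cheap} gives $e(s) - e(t) \ge \frac74$, and therefore
\begin{equation} \label{badpair}
e(s) > \tfrac12 \qquad \text{and} \qquad e(t) < -\tfrac12.
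\end{equation}
By a greedy sweep of constant radius, we choose a maximal family of pairwise disjoint bad pairs.
For each chosen pair $(s, t)$, we move one of the corresponding customers from $s$ to $t$.
Let $d'$ denote the new loads, and let $e' = d' - y$.
By \eqref{badpair}, the servers in the chosen pairs have $|e'| < \frac12$.
The other loads do not change, so $|e'| < \frac54$ everywhere.
We show that the new assignment is stable.

Assume that a customer $c$ has stayed at $s = a(c)$, and $d'(s) \ge d'(t) + 2$ for some $t \in N(c)$.
The argument for \eqref{badpair} gives $e'(s) > \frac12$ and $e'(t) < -\frac12$.
So neither $s$ nor $t$ is in a chosen pair, and their loads have not changed.
Then $(s, t)$ is a bad pair disjoint from the chosen ones, which contradicts maximality.

Now assume that $c$ was moved from $s$ to $t$.
Then for every $u \in N(c)$,
\begin{equation*}
d'(t) = d(t) + 1 \le d(s) - 1 < y(s) + \tfrac14 \mathop{\le}^{\eqref{cheap}} y(u) + \tfrac12 < d'(u) + \tfrac74.
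\end{equation*}
As the loads are integers, we get $d'(t) \le d'(u) + 1$.
\end{proof}

\subsection{Proof of Theorem~\ref{lower} and Corollary~\ref{tight}} \label{subsec:lower}

We may assume that $L \ge 30$, as Theorem~\ref{lower} is trivial otherwise.
Let $m = L^2$ and $D = \lfloor L / 15 \rfloor$.
For each problem, we construct two instances that look like a long path and differ only at one end.
Stability will bound the second differences of the amount of load passed along the path.
The following discrete form of Landau's inequality shows that this amount can then change only slowly.

\begin{Lemma} \label{landau}
Let $g_0, g_1, \ldots, g_{2L-1} \in [0, m]$, and assume that
\begin{equation} \label{second}
\forall i \in \{1, \ldots, 2L-2\} \colon \quad |g_{i-1} - 2 g_i + g_{i+1}| \le 5.
\end{equation}
Then $|g_D - g_0| < (m - 1)/4$.
\end{Lemma}

\begin{proof}
Let $0 \le i, j \le L - 1$.
By \eqref{second}, the increments $g_{i+j+1} - g_{i+j}$ and $g_{i+1} - g_i$ differ by at most $5j$.
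Summing over $j$, we get
\begin{equation*}
L\, |g_{i+1} - g_i| \le |g_{i+L} - g_i| + \tfrac52 L (L-1) \le \tfrac72 L^2.
\end{equation*}
Hence, $|g_D - g_0| \le \frac72 L D \le \frac{7}{30} m < \frac{m-1}{4}$.
\end{proof}

We start with the orientation problem.
Let $V_1, \ldots, V_{2L}$ be disjoint sets of $m$ vertices.
The graph $G_0$ consists of all edges between $V_i$ and $V_{i+1}$, for each $1 \le i \le 2L - 1$.
The graph $G_1$ is obtained from $G_0$ by adding all edges inside $V_1$.
Both graphs have maximum degree $2m \le \Delta$, and they have $2L^3 \le n$ vertices.
We add isolated vertices to make this number exactly $n$.

Given an orientation of one of these graphs, let $m g_0$ be the number of edges inside $V_1$.
For $1 \le i \le 2L - 1$, let $m g_i$ be the number of edges oriented from $V_i$ to $V_{i+1}$.
Thus $g_0 = 0$ in $G_0$, $g_0 = (m-1)/2$ in $G_1$, and all $g_i$ are in $[0, m]$.

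\begin{Lemma} \label{smooth}
Every stable orientation of $G_0$ or $G_1$ satisfies \eqref{second}.
\end{Lemma}

\begin{proof}
First we show that the loads within a set $V_i$ differ by at most 2.
Assume that $v, v' \in V_i$ and $d(v) \ge d(v') + 3$.
Apart from each other, $v$ and $v'$ have the same neighbors, and $v$ receives more edges from these common neighbors than $v'$ does.
So there is a vertex $u$ with $v' \to u \to v$.
Then stability gives $d(v) \le d(u) + 1 \le d(v') + 2$, a contradiction.

For $1 \le i \le 2L - 1$, the average load in $V_i$ is $\mu_i = g_{i-1} + m - g_i$.
Consequently,
\begin{equation} \label{mudiff}
g_{i-1} - 2 g_i + g_{i+1} = \mu_i - \mu_{i+1} \qquad (1 \le i \le 2L - 2).
\end{equation}
If $g_i = m$, then the left-hand side is at most 0.
If $g_i < m$, then there is an edge $u \to v$ with $u \in V_{i+1}$ and $v \in V_i$, so
\begin{equation*}
\mu_i \le d(v) + 2 \le d(u) + 3 \le \mu_{i+1} + 5.
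\end{equation*}
In both cases, the value in \eqref{mudiff} is at most 5.
Similarly, if $g_i = 0$, then the left-hand side is at least 0.
If $g_i > 0$, then an edge from $V_i$ to $V_{i+1}$ shows that $\mu_{i+1} \le \mu_i + 5$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lower}]
Consider first the orientation problem.
Let $E$ be the event that the outputs of the vertices in $V_D$ give $g_D < (m-1)/4$.
By Lemmas~\ref{landau} and~\ref{smooth}, the event $E$ holds for every stable orientation of $G_0$, and it fails for every stable orientation of $G_1$.

Let us use the same identifiers in the two graphs.
Then the initial information of a vertex can differ only if it belongs to $V_1$, and the distance of $V_1$ from $V_D$ is $D - 1$.
Hence, if the algorithm uses at most $D - 2$ rounds, then $E$ has the same probability in $G_0$ and in $G_1$.
So the two success probabilities add up to at most 1, which is a contradiction.

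For the assignment problem, take servers $s_0, s_1, \ldots, s_{2L}$.
For each $1 \le i \le 2L - 1$, take $m$ customers with $N(c) = \{s_i, s_{i+1}\}$, and let $g_i$ be the number of those assigned to $s_{i+1}$.
Take $m$ further customers, with $N(c) = \{s_0\}$ in the first instance and $N(c) = \{s_1\}$ in the second one.
We put $g_0 = 0$ and $g_0 = m$, respectively.
The degrees of the servers are at most $2m \le \Delta$.
There are $2L + 1 + 2Lm \le 3L^3 \le n$ nodes, and we add isolated servers if necessary.

For $1 \le i \le 2L - 1$, the load of $s_i$ is $\mu_i = g_{i-1} + m - g_i$, so \eqref{mudiff} holds again.
In a stable assignment, $g_i < m$ implies $\mu_i \le \mu_{i+1} + 1$, and $g_i > 0$ implies $\mu_{i+1} \le \mu_i + 1$.
This yields \eqref{second} as in the proof of Lemma~\ref{smooth}.
By Lemma~\ref{landau}, the event $g_D < (m-1)/4$ holds for all stable assignments of the first instance, and for none of the second.
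It is determined by the customers between $s_D$ and $s_{D+1}$, whose distance from $s_1$ is $2D - 1$.
We get the same contradiction as before.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{tight}]
The first statement follows by comparing Theorems~\ref{upper} and~\ref{lower}.
For the second one, apply them with $\Delta = n$.
\end{proof}

\section{Non-signaling algorithms}

The lower bound uses very little about the model of computation.
Following Gavoille, Kosowski and Markiewicz \cite{GaKoMa}, let us regard an algorithm simply as a rule that assigns a distribution of outputs to each input network.
The rule is \emph{non-signaling beyond distance $T$} if, for given $n$ and $\Delta$, the joint distribution of the outputs on any set $U$ of nodes is determined by the $T$-neighborhood of $U$, including the initial information of its nodes.
Every algorithm with $T$ rounds has this property, even if the nodes are quantum computers that send qubits and share an entangled state prepared independently of the input.

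\begin{Theorem} \label{nonsignaling}
Let $L$ be as in Theorem~\ref{lower}.
Assume that a rule is non-signaling beyond distance $T$, and it solves one of the two problems with probability greater than $1/2$ on every instance with parameters $n$ and $\Delta$.
Then $T \ge \lfloor L/15 \rfloor - 1$.
\end{Theorem}

\begin{proof}
In Subsection~\ref{subsec:lower}, we only used that for $T \le D - 2$, the event $g_D < (m-1)/4$ has the same probability in the two instances.
This follows from the non-signaling property, applied to the set $V_D$, or to the set of customers between $s_D$ and $s_{D+1}$.
\end{proof}

Together with Theorem~\ref{upper}, this shows that quantum communication can speed up the two problems by at most a factor polylogarithmic in $n$.

Some dependence on $n$ is necessary in Theorem~\ref{upper}, because of the $\Omega(\Delta)$ bound in \cite{BKRSU}.
For algorithms whose running time must be a function of $\Delta$ alone, the gap between $\Omega(\Delta)$ and $O(\Delta^4)$ is not narrowed by our results.

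\end{document}
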